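\documentclass[11pt, leqno]{article}
\usepackage[total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{THM}{\textbf{Theorem}}[section]
\newtheorem{LEM}[THM]{\textbf{Lemma}}
\newtheorem{CON}[THM]{\textbf{Conjecture}}
\newtheorem*{THM1}{\textbf{Theorem 1.2}}
\newtheorem*{THM2}{\textbf{Theorem 1.6}}

\newcommand{\pf}{\noindent\textbf{Proof}.\quad}
\newcommand{\pbar}{\overline{\varphi}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\XX}{\mathcal{X}}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{Distinguishing edge colorings of graphs\\ with large maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\emph{\textbf{Abstract}.}
A proper edge coloring distinguishes two vertices if they are incident with
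different sets of colors. Zhang, Liu and Wang conjectured in 2002 that every
connected graph $G$ on at least three vertices, other than $C_5$, has a proper
edge coloring with $\Delta(G)+2$ colors that distinguishes all adjacent vertices.
For large maximum degree, Hatami obtained the bound $\Delta(G)+300$, and Joret and
Lochet lowered it to $\Delta(G)+19$. We prove the conjecture for all graphs of
sufficiently large maximum degree, with no condition on their order or minimum
degree. We deduce this from a general theorem on distinguishing prescribed pairs
of vertices with one additional color. The same theorem proves the
Burris--Schelp conjecture, on distinguishing all pairs of vertices, for large
$n$-vertex graphs of minimum degree at least a fixed power of $\log n$.

\vspace{2mm}

\section{Introduction}

Graphs are finite and simple. Multigraphs are finite and loopless, and can have
parallel edges. For a multigraph $G$ and $u,v\in V(G)$, we use $N_G(v)$ for the
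neighborhood of $v$, $d_G(v)$ for the number of edges at $v$, and $e_G(u,v)$ for
the number of edges joining $u$ and $v$. The largest value of $e_G(u,v)$ is
$\mu(G)$, and $\Delta(G)$ and $\delta(G)$ are the maximum and minimum degrees. We
abbreviate $\{1,\ldots,q\}$ to $[1,q]$. Logarithms are natural.

An \emph{edge $q$-coloring} $\varphi$ of $G$ gives each edge a color from $[1,q]$
so that edges with a common end get different colors, and $\chi'(G)$ is the least
$q$ for which one exists. Let $\varphi(v)$ be the set of colors on the edges at
$v$. We say that $\varphi$ \emph{distinguishes} $u$ and $v$ if
$\varphi(u)\ne\varphi(v)$. Vertices of different degrees are always
distinguished.

Much of edge coloring theory asks how close a simple counting bound is to the
truth. By Vizing's theorem~\cite{Vizing}, the bound $\chi'(G)\ge\Delta(G)$ is off
by at most one for every graph. The overfull conjecture of Chetwynd and Hilton
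predicts that, in dense graphs, counting the edges in odd sets gives the exact
value. Plantholt and Shan~\cite{PS} proved this for large graphs of even order
$n$ and minimum degree at least $(1+\varepsilon)n/2$, and Chen, Folz and
Shan~\cite{CFS} have now proved the conjecture for all large graphs. The argument
in~\cite{PS} depends on controlling where each color is missing. Here we control
the set of colors missing at each vertex, in graphs that need not be dense. The
best known problem of this kind concerns $\chi'_a(G)$, the least $q$ such that
some edge $q$-coloring of $G$ distinguishes every two adjacent vertices.

\begin{CON}[Zhang, Liu and Wang~\cite{ZLW}]\label{con:avd}
If $G$ is a connected graph on at least three vertices and $G\ne C_5$, then
$\chi'_a(G)\le\Delta(G)+2$.
\end{CON}

The bound cannot be lowered. In an edge $n$-coloring of $K_n$ with $n$ even,
every vertex misses one color and every color is missed an even number of times,
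so two vertices miss the same color. Balister, Gy\H{o}ri, Lehel and
Schelp~\cite{BGLS} verified Conjecture~\ref{con:avd} for bipartite graphs and for
graphs of maximum degree three, and proved that
$\chi'_a(G)\le\Delta(G)+O(\log\chi(G))$. Hatami~\cite{Hatami} showed that
$\chi'_a(G)\le \Delta(G)+300$ when $\Delta(G)$ is large, and Joret and
Lochet~\cite{JL} replaced $300$ by $19$. The total coloring conjecture, which has
the same bound $\Delta(G)+2$, was recently proved for large maximum
degree~\cite{total}. A total coloring need not distinguish adjacent vertices,
however, as their edges can miss the same two colors. Our main result settles
Conjecture~\ref{con:avd} for large maximum degree.

\begin{THM}\label{thm:avd}
There exists $\Delta_0$ such that every graph $G$ with $\Delta(G)\ge\Delta_0$ and
with no isolated edge satisfies $\chi'_a(G)\le\Delta(G)+2$.
\end{THM}

An older problem concerns $\chi'_s(G)$, the least number of colors in an edge
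coloring that distinguishes all pairs of vertices. Let $n_d$ be the number of
vertices of degree $d$, and let $k(G)$ be the least $k$ such that
$\binom{k}{d}\ge n_d$ for all $d$. Counting color sets gives
$\chi'_s(G)\ge k(G)$.

\begin{CON}[Burris and Schelp~\cite{BS}]\label{con:bs}
If a graph $G$ has no isolated edge and at most one isolated vertex, then
$\chi'_s(G)\le k(G)+1$.
\end{CON}

Conjecture~\ref{con:bs} holds for unions of cycles and for unions of
paths~\cite{BBS}. Balister, Kostochka, Li and Schelp~\cite{BKLS} proved it for
$n$-vertex graphs with $\Delta(G)\ge\sqrt{2n}+4$ and $\delta(G)\ge5$. Gao, Shan
and Wang~\cite{GSW} found the exact value $\chi'_s(G)=d+2$ for $d$-regular graphs
of large even order $n$ with $d\ge(1+\varepsilon)n/2$. We reach much sparser
graphs in both statements.

\begin{THM}\label{thm:bs}
There exists $n_0$ such that every graph $G$ on $n\ge n_0$ vertices has the
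following properties.
\begin{enumerate}[(a)]
\item If $\delta(G)\ge\lceil\log n\rceil^{110}$, then $\chi'_s(G)\le k(G)+1$.
\item If $G$ is $d$-regular and $d+2\le n\le d^{1+1/111}$, then
$\chi'_s(G)=d+2$.
\end{enumerate}
\end{THM}

Between the two problems lies $\chi'_{a,r}(G)$, for which only vertices at
distance at most $r$ must be distinguished. Przyby\l o~\cite{Przybylo} bounded
$\chi'_{a,r}(G)-\Delta(G)$ in terms of $r$ and $\varepsilon$ when
$\delta(G)\ge\varepsilon\Delta(G)$. We determine the best constant for $r\ge4$,
under a weaker degree condition.

\begin{THM}\label{thm:dist}
For every integer $r\ge1$ there exists $\Delta_r$ such that
$\chi'_{a,r}(G)\le\Delta(G)+r+1$ for every graph $G$ with
$\Delta(G)\ge\Delta_r$ and $\delta(G)\ge(\log\Delta(G))^{111}$. For each $r\ge4$,
equality holds for some regular graphs of arbitrarily large degree.
\end{THM}

All three theorems follow from one result, in which an auxiliary graph $F$ lists
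the pairs to be distinguished.

\begin{THM}\label{thm:main}
There exists $L_0$ such that the following holds for every integer $L\ge L_0$.
Let $G$ be a multigraph with $\mu(G)\le2$, and let $q$ be an integer with
$\chi'(G)\le q\le e^L$. Let $F$ be a graph on $V(G)$ with $\Delta(F)\le e^L$,
each edge of which joins two vertices of equal degree in $G$. Suppose that every
vertex $v$ with $d_F(v)>0$ satisfies
\[
d_G(v)\ge L^{110}\qquad\text{and}\qquad d_F(v)\le L\binom{q}{d_G(v)}.
\]
Then some edge $(q+1)$-coloring of $G$ distinguishes the ends of every edge
of $F$.
\end{THM}

We have not optimized the constants. The proofs do not cover
Conjecture~\ref{con:avd} for small maximum degree, or Conjecture~\ref{con:bs} for
small minimum degree.

Section 2 collects our tools, chiefly a lemma that spreads out the color sets of
an arbitrary edge coloring without adding a color. Section 3 derives
Theorems~\ref{thm:avd}, \ref{thm:bs} and~\ref{thm:dist} from
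Theorem~\ref{thm:main}, whose proof occupies Section 4.

\section{Notation and preliminaries}

For an edge $q$-coloring $\varphi$ of a multigraph, put
$\pbar(v)=[1,q]\setminus\varphi(v)$. The edges with two given colors $\alpha$ and
$\beta$ form disjoint paths and even cycles. We call these paths the
\emph{$(\alpha,\beta)$-paths}. A vertex is an end of one of them exactly when it
is incident with just one of the two colors. Exchanging $\alpha$ and $\beta$ on
such a path gives another edge $q$-coloring, and changes $\varphi(v)$ only at the
two ends.

Vizing's fan argument gives the following extension theorem. It is an immediate
consequence of the fan equation~\cite[Theorem 2.1]{SSTF}.

\begin{THM}[\cite{Vizing,SSTF}]\label{thm:fan}
Let $G$ be a multigraph, let $q\ge\Delta(G)$, and let $x$ be an end of an edge
$e$. If $\chi'(G-e)\le q$, and $d_G(z)+e_G(x,z)\le q$ for all $z\in N_G(x)$, then
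$\chi'(G)\le q$.
\end{THM}

We use a standard form of the Lov\'asz Local Lemma; see~\cite[Chapter 19]{MR}.

\begin{LEM}[Local Lemma]\label{lem:lll}
Consider finitely many events, each determined by a specified subset of a family
of independent random variables. Suppose that, for each event, the probabilities
of that event and of all others sharing a variable with it sum to at most $1/4$.
Then with positive probability none of the events occurs.
\end{LEM}

\begin{LEM}\label{lem:tail}
Let $Y_1,\ldots,Y_N$ be functions, with values in the real interval from $0$ to
$1$, of a family of independent random variables. Suppose that each variable
affects at most $m$ of them, and let $Y=\sum_iY_i$. Then, for $a>0$ and
$0<\theta\le1$,
\begin{enumerate}[(i)]
\item $\Pr\big(Y\ge(1+\theta)\E Y+a\big)\le\exp(-\theta a/m)$;
\item $\Pr\big(|Y-\E Y|\ge a\big)\le2\exp\big(-2a^2/(mN)\big)$.
\end{enumerate}
\end{LEM}

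\pf Finner's generalization of H\"older's inequality~\cite{Finner} gives
\[
\E e^{\lambda Y}\le\prod_i\big(\E e^{m\lambda Y_i}\big)^{1/m}
\]
for every real $\lambda$. With $\lambda=\theta/m$, the right side is at most
$\exp((e^\theta-1)\E Y/m)\le\exp(\lambda(1+\theta)\E Y)$, and Markov's inequality
gives (i). By Hoeffding's lemma, the same inequality gives
$\E e^{\lambda(Y-\E Y)}\le\exp(mN\lambda^2/8)$. Taking $\lambda=\pm4a/(mN)$ gives
(ii).
\qed

\begin{LEM}\label{lem:matching}
Let $B$ be a bipartite multigraph and $R\subseteq V(B)$. Suppose that each vertex
of $R$ can divide one unit of weight among its neighbors so that no vertex
receives more than one unit in total. Then $B$ has a matching that covers $R$.
\end{LEM}

\pf The weights show that $R$ satisfies Hall's condition. So, for each side of
$B$, some matching covers the vertices of $R$ on that side. The
Mendelsohn--Dulmage theorem~\cite{MD} says that if two sets on opposite sides can
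each be covered by a matching, then so can their union.
\qed

\medskip

A \emph{pairing} is a set of $\lfloor q/2\rfloor$ disjoint pairs from $[1,q]$.
For a pairing $M$, let $\pi_M$ be the random permutation of $[1,q]$ that
transposes each pair of $M$ independently with probability $1/2$. The next lemma
says that a short, fixed sequence of pairings mixes the colors well. Shuffles of
this type are well studied; see, for example,~\cite{HMR}. The proof combines the
usual contraction bound on eigenvalues~\cite[Theorem 13.1]{LP} with a discrete
form of Liggett's inequality for the symmetric exclusion
process~\cite[Chapter VIII]{Liggett}.

\begin{LEM}\label{lem:pairings}
Let $L\ge2$ and $q$ be integers with $8L\le q\le e^L$, and let $T=20L^2$. There
are pairings $M_1,\ldots,M_T$ with the following property. Let
$\pi=\pi_{M_T}\circ\cdots\circ\pi_{M_1}$, with independent factors, and let
$p(s,j)$ be the maximum of $\Pr(C\subseteq\pi(S))$ over all $S,C\subseteq[1,q]$
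with $|S|=s$ and $|C|=j$. Then
\begin{enumerate}[(i)]
\item $p(s,j)\le2\binom{s}{j}\big/\binom{q}{j}$ whenever $j\le2L$;
\item $p(s,j)\le\big(1-\frac{q-s}{2q}\big)^j$ for all $j$.
\end{enumerate}
\end{LEM}

\pf Fix $j\in[1,2L]$, and consider real functions on the $j$-subsets of $[1,q]$,
with the standard inner product. For a pairing $M$, put
$(P_Mf)(A)=\E f(\pi_M(A))$. As $\pi_M$ is uniform on a group of permutations,
$P_M$ is an orthogonal projection, and it fixes the constant functions. Let $P$
be the average of $P_M$ over all pairings. Then $P$ is symmetric, and
$(Pf)(A)=\E f(\rho(A))$, where $\rho=\pi_M$ for a uniformly random pairing $M$.

Let $\Lip(f)$ be the maximum of $|f(A)-f(\tau(A))|$ over all $j$-sets $A$ and
transpositions $\tau$. It is positive unless $f$ is constant. Suppose that $\tau$
transposes $\alpha\in A$ and $\beta\notin A$. The distribution of $\rho$ is
invariant under conjugation, so $\rho\tau$ and $\tau\rho$ have the same
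distribution. Hence
\begin{align*}
|(Pf)(A)-(Pf)(\tau(A))|&\le\E\,|f(\rho(A))-f(\tau\rho(A))|\\
&\le\Lip(f)\cdot\Pr\big(|\rho(A)\cap\{\alpha,\beta\}|=1\big).
\end{align*}
With probability at least $(q-j-1)/q\ge2/3$, the pairing $M$ pairs $\alpha$ with
a color outside $A\cup\{\beta\}$. Given such an $M$, the event
$\alpha\in\rho(A)$ has probability $1/2$ and is independent of the event
$\beta\in\rho(A)$. Thus $\Lip(Pf)\le\frac23\Lip(f)$, and every nonconstant
eigenfunction of $P$ has eigenvalue at most $2/3$. So, if $f$ is orthogonal to
the constants, the average of $\|P_Mf\|^2$ over all $M$ is
\begin{equation}\label{eq:contract}
\langle f,Pf\rangle\le\tfrac23\|f\|^2.
\end{equation}

For each $C\subseteq[1,q]$ with $1\le|C|\le2L$, let $f_C$ be the function on
$|C|$-sets given by $f_C(A)=\mathbf 1_{A=C}-1/\binom{q}{|C|}$. These functions
are orthogonal to the constants, and $\sum_C\|f_C\|^2\le q^{2L}$.
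By~\eqref{eq:contract}, we can choose $M_T,M_{T-1},\ldots,M_1$, in this order, so
that
\[
\sum_C\|P_{M_1}\cdots P_{M_T}f_C\|^2\le(2/3)^Tq^{2L}\le e^{-8L^2}q^{2L}
\le q^{-6L}.
\]
For $|A|=|C|=j$, the value of $P_{M_1}\cdots P_{M_T}f_C$ at $A$ is
$\Pr(\pi(A)=C)-1/\binom qj$. Its absolute value is at most $q^{-3L}$, and so
\begin{equation}\label{eq:uniform}
\frac12\le\binom qj\Pr(\pi(A)=C)\le2\qquad\text{for all } j\le 2L.
\end{equation}
Summing over the $j$-subsets $A$ of $S$ proves (i).

For (ii), consider the following property of a random set $Q\subseteq[1,q]$:
\begin{equation}\label{eq:negative}
\Pr(C\subseteq Q)\le\prod_{\alpha\in C}\Pr(\alpha\in Q)
\qquad\text{for all } C\subseteq[1,q].
\end{equation}
It holds for a fixed set. We check that it is preserved when two colors
$\alpha,\beta$ are transposed with probability $1/2$, independently of $Q$. This
operation replaces both $a=\Pr(\alpha\in Q)$ and $b=\Pr(\beta\in Q)$ by
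$(a+b)/2$. If $C$ contains neither color, nothing changes. If $C$ contains
exactly one, the new inequality is the average of two old ones. If $C$ contains
both, the left side is unchanged, and $ab\le((a+b)/2)^2$. Therefore $Q=\pi(S)$
satisfies~\eqref{eq:negative}. By~\eqref{eq:uniform} with $j=1$, we have
$\Pr(\alpha\notin\pi(S))\ge(q-|S|)/(2q)$ for every $\alpha$, and (ii) follows.
\qed

\medskip

Exchanges along two-colored paths are the standard way to equalize color classes,
as in~\cite{PS}. In~\cite{BKLS} they are used to balance the numbers of vertices
with each color set over the whole graph. We need a balance that holds in many
overlapping vertex sets at once. The point of the next proof is that an exchange
affects only two color sets, however long the path is. So the Local Lemma applies
whatever the order of the multigraph.

\begin{LEM}\label{lem:shuffle}
Let $L$ be sufficiently large, let $8L\le q\le e^L$, and let $p(s,j)$ be as in
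Lemma~\ref{lem:pairings}. Let $G$ be a multigraph with $\chi'(G)\le q$. Let $\XX$
be a family of subsets of $V(G)$, each of size at most $e^L$, such that every
vertex lies in at most $2e^L$ of them. Then $G$ has an edge $q$-coloring
$\varphi$ such that, for every $X\in\XX$ and every $C\subseteq[1,q]$, with
$j=|C|$,
\begin{align}
|\{u\in X: C\subseteq\varphi(u)\}|&\le3\sum_{u\in X}p(d_G(u),j)+(j+1)L^6,
\label{eq:present}\\
|\{u\in X: C\subseteq\pbar(u)\}|&\le3\sum_{u\in X}p(q-d_G(u),j)+(j+1)L^6.
\label{eq:missing}
\end{align}
\end{LEM}

\pf Take $T$ and $M_1,\ldots,M_T$ from Lemma~\ref{lem:pairings}. For
$0\le i\le T$ and $C,S\subseteq[1,q]$, define
\[
g_i(C,S)=\Pr\big(C\subseteq\pi_{M_T}\circ\cdots\circ\pi_{M_{i+1}}(S)\big).
\]
Then $g_0(C,S)\le p(|S|,|C|)$, and $g_T(C,S)$ is the indicator of $C\subseteq S$.
Also $g_{i-1}(C,S)=\E\,g_i(C,\pi_{M_i}(S))$ for $i\ge1$.

Starting from any edge $q$-coloring $\varphi_0$, we construct edge $q$-colorings
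$\varphi_1,\ldots,\varphi_T$. To each pair $(X,C)$ we attach two sequences, with
$i$th terms
\[
\sum_{u\in X}g_i(C,\varphi_i(u))\qquad\text{and}\qquad
\sum_{u\in X}g_i(C,\pbar_i(u)).
\]
We will ensure that each such sequence $(Y_i)$ satisfies
\begin{equation}\label{eq:round}
Y_i\le(1+1/T)Y_{i-1}+2T(2j+4)L,\qquad\text{where } j=|C|.
\end{equation}

Suppose that $\varphi_{i-1}$ has been fixed. For each $\{\alpha,\beta\}\in M_i$
and each $(\alpha,\beta)$-path of $\varphi_{i-1}$, toss an independent fair coin
to decide whether to exchange the two colors on that path. The pairs of $M_i$ are
disjoint, so the result $\varphi_i$ is an edge $q$-coloring. A vertex $u$ is an
end of exactly one of these paths for each pair of $M_i$ that meets
$\varphi_{i-1}(u)$ in one color, and of no others. Hence $\varphi_i(u)$ has the
distribution of $\pi_{M_i}(\varphi_{i-1}(u))$. Taking complements gives the same
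statement for the missing colors. It follows that $\E Y_i=Y_{i-1}$.

Each coin affects at most two terms of $Y_i$. By Lemma~\ref{lem:tail}(i) with
$m=2$ and $\theta=1/T$, inequality~\eqref{eq:round} fails with probability at
most $e^{-(2j+4)L}$. Its failure is determined by the coins of the at most
$q|X|\le e^{2L}$ paths with an end in $X$. For each path, at most $4e^L$ members
of $\XX$ contain one of its ends. So a failure event and those sharing a coin
with it have total probability at most
\[
e^{2L}\cdot4e^L\cdot2\sum_{j\ge0}q^je^{-(2j+4)L}\le16e^{-L}\le\frac14.
\]
By the Local Lemma, we can fix $\varphi_i$ so that~\eqref{eq:round} holds for all
the sequences.

After $T=20L^2$ rounds, each sequence satisfies
\[
Y_T\le3\big(Y_0+2T^2(2j+4)L\big)\le3Y_0+9600(j+1)L^5\le 3Y_0+(j+1)L^6.
\]
Thus $\varphi=\varphi_T$ is the required coloring.
\qed

\section{Proofs of Theorems~\ref{thm:avd}, \ref{thm:bs} and~\ref{thm:dist}}

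In the first proof, our treatment of vertices of small degree
follows~\cite{Hatami,JL}.

\begin{THM1}
There exists $\Delta_0$ such that every graph $G$ with $\Delta(G)\ge\Delta_0$ and
with no isolated edge satisfies $\chi'_a(G)\le\Delta(G)+2$.
\end{THM1}

\pf Let $\Delta=\Delta(G)$ be large, and put $q=\Delta+1$,
$L=\lceil\log q\rceil$ and $d_0=L^{110}$. Then $L\ge L_0$ and $4d_0<\Delta$. Call
a vertex \emph{small} if its degree is less than $d_0$, and \emph{large}
otherwise. Let $H$ be the subgraph of $G$ induced on the small vertices.

Form a multigraph $G^*$ by contracting every edge that is a component of $H$. A
contracted vertex has degree less than $2d_0$, and all its neighbors are large.
Hence $\mu(G^*)\le2$, and every edge of $G^*$ has an uncontracted end. If $x$ is
uncontracted and $z\in N_{G^*}(x)$, then $d_{G^*}(z)+e_{G^*}(x,z)\le q$. Indeed,
this sum is at most $\Delta+1$ when $z$ is uncontracted, and at most $2d_0+2$
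otherwise. Adding the edges one at a time and applying Theorem~\ref{thm:fan}, we
get $\chi'(G^*)\le q$.

Let $F$ be the graph on $V(G^*)$ whose edges are the edges of $G$ between large
vertices of equal degree. A large vertex $v$ has the same degree in $G$ and in
$G^*$, and $d_F(v)\le\Delta<\binom{q}{d_G(v)}$ because $1\le d_G(v)\le q-1$. By
Theorem~\ref{thm:main}, some edge $(\Delta+2)$-coloring of $G^*$ distinguishes
the ends of every edge of $F$.

Transfer this coloring to $G$, and give each contracted edge $uv$ a color not yet
used at $u$ or $v$. This is the only color that $u$ and $v$ share. At least one
of them has another edge, so they are distinguished. Call an edge \emph{bad} if
its ends are not distinguished. The ends of a bad edge have equal degree, so
every bad edge now lies in a component of $H$ with at least two edges.

Let $uv$ be bad. By symmetry, we may assume that $u$ has a neighbor $w\ne v$ in
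$H$. Recolor $uw$ with a color missing at both $u$ and $w$, chosen so that no
other edge at $u$ or $w$ is bad afterwards. Each such edge excludes at most one
color, so fewer than $4d_0$ colors are excluded in all, and the choice is
possible. Whether $uw$ is bad does not depend on its own color, and the color
sets of all vertices other than $u$ and $w$ are unchanged. Hence $uv$ ceases to
be bad, and no new bad edge appears. Repeating this removes all the bad edges.
\qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:bs}}.\quad
Let $F$ join every two vertices of equal degree.

For (a), put $q=k(G)$ and $L=\lceil\log n\rceil$. Every degree $d$ lies in
$[1,n-1]$, so $\binom nd\ge n$. Hence $\Delta(G)\le q\le n\le e^L$. If
$q>\Delta(G)$, then $\chi'(G)\le q$ by Vizing's theorem. If $q=\Delta(G)$, then
the definition of $k(G)$ shows that just one vertex $x$ has degree $q$. In that
case $\chi'(G-x)\le q$ by Vizing's theorem, and Theorem~\ref{thm:fan} lets us add
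the edges at $x$ one at a time. Finally, a vertex of degree $d$ has fewer than
$n_d\le\binom qd$ neighbors in $F$. So Theorem~\ref{thm:main} gives
$\chi'_s(G)\le q+1$.

For (b), put $q=d+1$ and $L=\lfloor d^{1/110}\rfloor$. As $n$ is large, so is
$d$, and we have $n\le e^L$ and $n\le L(d+1)=L\binom qd$. Theorem~\ref{thm:main}
gives $\chi'_s(G)\le d+2$. Equality holds because $\binom{d+1}{d}<n$.
\qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:dist}}.\quad
Let $\Delta=\Delta(G)$ be large in terms of $r$, and put $q=\Delta+r$ and
$L=\lceil r\log(2\Delta)\rceil$. Then $\chi'(G)\le q\le e^L$, $L\ge r!$ and
$L^{110}\le(\log\Delta)^{111}$. Let $F$ join every two vertices of equal degree
at distance at most $r$, so that $\Delta(F)\le\Delta^r\le e^L$. Every degree $d$
satisfies $r\le d\le q-r$, and hence
$\binom qd\ge\binom qr\ge\Delta^r/r!$. Theorem~\ref{thm:main} now gives the upper
bound.

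For sharpness, take the de Bruijn graph on the words of length $r$ over $m$
letters. Two distinct words are adjacent if one arises from the other by deleting
the first letter and appending a letter. This graph has $m^r$ vertices, maximum
degree at most $2m$ and diameter at most $r$. Let $G$ be any $2m$-regular graph
containing it. If $r\ge4$, then $r!>2^r$, so $m^r>\binom{2m+r}{2m}$ for large
$m$. Thus $2m+r$ colors do not provide enough color sets, and
$\chi'_{a,r}(G)\ge2m+r+1$.
\qed

\section{Proof of Theorem~\ref{thm:main}}

The recoloring in Step 2 below is a cyclic version of Vizing's fan shift. In
Step 3 we split the vertices at random into two sides and find a color class
between them by Hall's theorem, an idea taken from~\cite{PS}.

\begin{THM2}
There exists $L_0$ such that the following holds for every integer $L\ge L_0$.
Let $G$ be a multigraph with $\mu(G)\le2$, and let $q$ be an integer with
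$\chi'(G)\le q\le e^L$. Let $F$ be a graph on $V(G)$ with $\Delta(F)\le e^L$,
each edge of which joins two vertices of equal degree in $G$. Suppose that every
vertex $v$ with $d_F(v)>0$ satisfies
\[
d_G(v)\ge L^{110}\qquad\text{and}\qquad d_F(v)\le L\binom{q}{d_G(v)}.
\]
Then some edge $(q+1)$-coloring of $G$ distinguishes the ends of every edge
of $F$.
\end{THM2}

\pf We take $L$ large enough for all the estimates below. We may assume that $F$
has an edge, so that $q\ge\Delta(G)\ge L^{110}$. Put
\[
\zeta=L^{-10},\qquad\eta=L^{-11},\qquad t=2L^{12},\qquad K=L^{20},\qquad
\gamma=L^{-32}.
\]
A vertex $v$ with $d_F(v)>0$ is \emph{full} if $d_G(v)\ge(1-\eta)q$, and
\emph{thin} otherwise. The ends of an edge of $F$ are both full or both thin. The
coloring is built in three steps, which we outline first.

\begin{enumerate}[Step 1]
\item We find an edge $q$-coloring $\varphi$ with two properties.
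\begin{enumerate}
\item[S1.1] If $v$ is full and $H$ is a set of at most $q-d_G(v)+1$ colors, then
at most $L^9$ vertices $u\in N_F(v)$ satisfy $\pbar(u)\subseteq H$.
\item[S1.2] Let $X$ be either $N_F(v)$ for a thin vertex $v$, or the set of thin
vertices in $N_G(x)$ for any vertex $x$. If $C$ is a set of $t$ colors, then at
most $L^{19}$ vertices $u\in X$ satisfy $C\subseteq\varphi(u)$.
\end{enumerate}

\item By permuting colors on stars, we turn $\varphi$ into an edge $q$-coloring
$\psi$. Each thin vertex is labeled \emph{settled} or \emph{unsettled}. An edge
$e$ at an unsettled vertex $u$ is \emph{safe for $u$} if no $w\in N_F(u)$
satisfies $\psi(u)\setminus\psi(w)=\{\psi(e)\}$. At the end of the step, the
following hold.
\begin{enumerate}
\item[S2.1] If $v$ is settled, then $|\varphi(v)\setminus\psi(v)|=1$. Every other
vertex $v$ has $\psi(v)=\varphi(v)$.
\item[S2.2] If $v$ is settled and $w\in N_F(v)$, then $\psi(v)\ne\psi(w)$.
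\item[S2.3] For every vertex $x$, at most $K^2$ edges join $x$ to an unsettled
vertex for which they are safe.
\end{enumerate}

\item We give the color $q+1$ to a matching that covers all unsettled vertices
and most full vertices. It is chosen so that the resulting coloring distinguishes
the ends of every edge of $F$.
\end{enumerate}

\begin{center}
Step 1: Spreading the color sets
\end{center}

Let $\XX$ consist of the sets $N_F(v)$ for $v\in V(G)$, together with the set of
thin vertices in $N_G(x)$ for each $x\in V(G)$. Each member has at most $e^L$
vertices, and each vertex lies in at most $2e^L$ members. Let $\varphi$ be the
coloring given by Lemma~\ref{lem:shuffle}.

To verify S1.1, let $v$ be full and $k=q-d_G(v)$. Every $u\in N_F(v)$ misses
exactly $k$ colors, so we may assume that $|H|\in\{k,k+1\}$.

Suppose first that $k\le2L$. By~\eqref{eq:missing} and
Lemma~\ref{lem:pairings}(i), a given $k$-set equals $\pbar(u)$ for at most
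\[
6d_F(v)\Big/\binom qk+(k+1)L^6\le6L+(2L+1)L^6
\]
vertices $u\in N_F(v)$. As $H$ has at most $2L+1$ subsets of size $k$, the total
is at most $L^9$.

Suppose next that $k>2L$. Choose two disjoint $L$-subsets of $H$. If
$\pbar(u)\subseteq H$, then $\pbar(u)$ omits at most one color of $H$, and so
contains one of these subsets. By Lemma~\ref{lem:pairings}(i), we have
$p(k,L)\le2\eta^L\le2e^{-L}$. So~\eqref{eq:missing} bounds the number of such
$u\in N_F(v)$ by $2(6+(L+1)L^6)\le L^9$. This proves S1.1.

If $u$ is thin, then Lemma~\ref{lem:pairings}(ii) gives
$p(d_G(u),t)\le(1-\eta/2)^t\le e^{-L}$. By~\eqref{eq:present}, the number of
vertices counted in S1.2 is at most $3+(t+1)L^6\le L^{19}$. This proves S1.2.

Note that $|A\setminus B|$ is a metric on the color sets of any fixed size. Call
two thin vertices $u,v$ \emph{close} if $uv\in E(F)$ and
$|\varphi(v)\setminus\varphi(u)|\le3$. This notion always refers to $\varphi$. A
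thin vertex $v$ has degree at least $4t$, so $\varphi(v)$ has four disjoint
$t$-subsets. If $u$ is close to $v$, then $\varphi(u)$ contains one of them.
By S1.2,
\begin{equation}\label{eq:close}
\text{every thin vertex is close to at most $4L^{19}\le K$ vertices.}
\end{equation}

\begin{center}
Step 2: Rotating colors on stars
\end{center}

Begin with $\psi=\varphi$ and with every thin vertex unsettled. Then S2.1 and
S2.2 hold. A \emph{rotation} at a vertex $x$ consists of distinct unsettled
vertices $u_1,\ldots,u_m$, where $m\ge2$, and edges $e_i$ joining $x$ to $u_i$,
such that
\begin{enumerate}[(i)]
\item no two of the vertices $u_i$ are close;
\item $e_i$ is safe for $u_i$ in the current coloring $\psi$, for each $i$;
\item $\psi(e_{i+1})\notin\psi(u_i)$ for each $i$, where $e_{m+1}=e_1$.
\end{enumerate}
To perform the rotation, simultaneously give each $e_i$ the color of $e_{i+1}$,
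and declare $u_1,\ldots,u_m$ settled.

The colors at $x$ are only permuted, and by (iii) each $u_i$ exchanges one color
for a color it was missing. So the coloring remains proper, the only color sets
that change are those of the $u_i$, and S2.1 is preserved.

To see that S2.2 is preserved, it suffices to compare the new set of each $u_i$
with that of each $w\in N_F(u_i)$. If $w\notin\{u_1,\ldots,u_m\}$, equality would
mean that $\psi(u_i)\setminus\psi(w)=\{\psi(e_i)\}$ before the rotation, contrary
to (ii). If $w=u_j$, equality would give
$|\varphi(u_i)\setminus\varphi(u_j)|\le2$, contrary to (i).

Perform rotations until none exists. The process ends because each rotation
reduces the number of unsettled vertices. From now on, $\psi$ is the final
coloring.

Suppose that S2.3 fails at $x$. As $\mu(G)\le2$, more than $K^2/2$ unsettled
vertices $u$ are joined to $x$ by an edge $e_u$ that is safe for $u$.
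By~\eqref{eq:close}, we can greedily choose a set $W$ of them, no two close, with
\[
|W|\ge\frac{K^2}{2(K+1)}>t+L^{19}.
\]
Define a digraph on $W$ with an arc from $u$ to $w$ whenever
$\psi(e_w)\notin\psi(u)$. It has no loops, and a directed cycle would be a
rotation. So we can order $W$ with every arc pointing forward. Then
$\psi(e_w)\in\psi(u)$ whenever $w$ precedes $u$.

Let $C$ be the set of colors $\psi(e_w)$ for the first $t$ vertices $w$ of $W$.
These edges all meet $x$, so $|C|=t$. Each later vertex $u$ is unsettled, and
hence $C\subseteq\psi(u)=\varphi(u)$. There are more than $L^{19}$ such vertices,
all of them thin neighbors of $x$. This contradicts S1.2 and proves S2.3.

\begin{center}
Step 3: Choosing the new color class
\end{center}

Call $u$ and $v$ \emph{twins} if $uv\in E(F)$ and $\psi(u)=\psi(v)$. By S1.1 and
S2.1, a full vertex has at most $L^9$ twins. Thin twins are close by S2.1, so
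every vertex has at most $K$ twins.

Two edges $e,f$ of $G$, possibly equal, \emph{clash} if there are an end $v$ of
$e$ and an end $u$ of $f$ such that
\begin{equation}\label{eq:clash}
uv\in E(F)\qquad\text{and}\qquad
\psi(v)\setminus\{\psi(e)\}=\psi(u)\setminus\{\psi(f)\}.
\end{equation}
Fix $e$ and its end $v$. If $v$ is full, then~\eqref{eq:clash} implies
$\pbar(u)\subseteq\pbar(v)\cup\{\psi(e)\}$, so S1.1 leaves at most $L^9$ choices
for $u$. If $v$ is thin, then~\eqref{eq:clash} and S2.1 imply that $u$ is close
to $v$, which leaves at most $K$ choices. In both cases $u$ determines $\psi(f)$,
and hence $f$. Thus every edge clashes with at most $2K$ edges. An edge clashes
with itself exactly when its ends are twins, so at most $2K$ edges at any vertex
do so.

For a full vertex $v$, let $E_v$ be the set of edges at $v$ that do not clash
with themselves. For an unsettled vertex $v$, let $E_v$ be the set of edges at
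$v$ that do not clash with themselves and are safe for $v$. A vertex
$w\in N_F(v)$ makes at most one edge unsafe for $v$, and if it does, then it is
close to $v$ by S2.1. So in both cases
\begin{equation}\label{eq:Ev}
|E_v|\ge d_G(v)-3K\ge(1-\eta)d_G(v).
\end{equation}

Make the following random choices, all independently. Put each vertex on one of
two sides, each with probability $1/2$. Mark each full vertex with probability
$\zeta$. Select each edge of $G$ with probability $\gamma$.

Let $Z$ be the set of marked vertices with no marked twin. Let $B$ be the
spanning submultigraph of $G$ formed by the selected edges that join the two
sides and clash with no selected edge. In particular, no edge of $B$ clashes with
itself. An edge that does not clash with itself belongs to $B$ with probability
at most $\gamma/2$, and at least
$(1-2K\gamma)\gamma/2\ge(1-\eta)\gamma/2$. Independently of $B$, a full vertex
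belongs to $Z$ with probability at least $\zeta(1-L^9\zeta)\ge0.9\zeta$.

We claim that the choices can be made so that the following hold.
\begin{enumerate}
\item[S3.1] For every full or unsettled vertex $v$, at least
$(1-3\eta)\gamma d_G(v)/2$ edges of $E_v$ belong to $B$.
\item[S3.2] For every vertex $x$, at most $(1-0.8\zeta)\gamma q/2$ edges of $B$
join $x$ to full vertices outside $Z$.
\end{enumerate}

Each count is a sum of indicators of edges at a single vertex. Condition on the
side of that vertex, which changes none of the probabilities above. The side of
another vertex now affects at most two indicators. A mark affects at most
$2(L^9+1)$ indicators, and the selection of an edge affects at most $2K+1$. So
Lemma~\ref{lem:tail}(ii) applies with $m=3K$.

By~\eqref{eq:Ev}, the mean of the count in S3.1 is at least
$(1-2\eta)\gamma d_G(v)/2$. The mean of the count in S3.2 is at most
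$(1-0.9\zeta)\gamma q/2$. Put $N=d_G(v)$ in the first case and $N=q$ in the
second. There are at most $N$ indicators, and a failure requires a deviation of
at least $\eta\gamma N/2$. As $N\ge L^{110}$, its probability is at most
\[
2\exp\left(-\frac{\eta^2\gamma^2N}{6K}\right)
=2\exp\left(-\frac{N}{6L^{106}}\right)\le e^{-L^3}.
\]
Each count is determined by choices within distance three of its vertex in
$G\cup F$, which has maximum degree at most $2e^L$. Hence each failure event
shares variables with at most $2(2e^L)^7$ others, and the Local Lemma proves the
claim. Fix such choices.

Let $R$ consist of all unsettled vertices and all full vertices outside $Z$. Each
$v\in R$ divides one unit of weight equally among the edges of $E_v\cap E(B)$,
and sends it to their other ends. By S3.1, a full vertex sends at most
$2/((1-4\eta)\gamma q)$ along each edge. An unsettled vertex sends at most
$3/(\gamma L^{110})$ along each edge, and uses only edges that are safe for it.
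By S3.2 and S2.3, the total weight received by any vertex is at most
\[
\frac{1-0.8\zeta}{1-4\eta}+\frac{3K^2}{\gamma L^{110}}
\le1-0.7\zeta+3L^{-38}<1.
\]
As $B$ is bipartite, Lemma~\ref{lem:matching} gives a matching $M$ of $B$ that
covers $R$. Recolor the edges of $M$ with the color $q+1$, and keep $\psi$ on all
other edges. This is an edge $(q+1)$-coloring of $G$.

Let $uv\in E(F)$. If $M$ covers exactly one of $u$ and $v$, then the color $q+1$
distinguishes them. If $M$ covers both, then equality of their new color sets
would give~\eqref{eq:clash} for two edges of $M$, possibly equal, contrary to the
definition of $B$. Finally, suppose that $M$ covers neither. Then $u,v\notin R$,
and their color sets are still $\psi(u)$ and $\psi(v)$. If they are thin, both
are settled, and S2.2 distinguishes them. If they are full, both lie in $Z$, so
they are not twins. In every case $u$ and $v$ are distinguished.
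\qed

\end{document}
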